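\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\Pl}{\mathcal P}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Mm}{\mathcal M}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm d}

\title{Convergence analysis of quasi-static contact with Coulomb friction for arbitrary friction coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the quasi-static evolution of a linearly elastic medium, in dimension two or three, with the Signorini conditions and the local Coulomb law on planar fractures. The existence theory for quasi-static Coulomb friction has so far required a small friction coefficient. We remove this restriction when the frictional zone avoids the fracture intersections and the outer boundary, and is surrounded by homogeneous isotropic material. The main estimate bounds the total variation of every solution of the incremental scheme, uniformly in the time step. Compactness and monotonicity arguments then give the convergence of the scheme, and hence the existence of an evolution. This evolution may jump, and its jumps obey the Coulomb law under a frozen load. The same results are obtained for all systems with finitely many degrees of freedom, and for the nonlocal Coulomb law in anisotropic bodies with curved boundaries.
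\end{abstract}

\section{Introduction}

Frictional sliding along fractures and faults controls the response of a rock mass to the injection or extraction of fluids. It plays a similar role in mechanical joints and brakes. For slowly varying loads, the reference model neglects inertia and couples linear elasticity with two interface laws. The Signorini conditions forbid interpenetration, and the Coulomb law bounds the tangential force by the product $Fp$ of a friction coefficient and the contact pressure. The mathematical study of this model goes back to Duvaut and Lions \cite{DL}. Two problems must be distinguished: the quasi-static problem, in which the friction law involves the slip velocity, and the incremental (or static) problem, which is one step of its implicit time discretisation.

The incremental problem was solved for small $F$ by Ne\v cas, Jaru\v sek and Haslinger \cite{NJH}; see \cite{EJK} for the later developments. Ballard and Iurlano \cite{BI1} solved it for every $F$ in two-dimensional isotropic elasticity.

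Much less is known about the quasi-static problem. To let the time step tend to zero, one needs a bound on the total variation of the discrete solutions. The usual way to get it is to compare two consecutive steps, and to absorb the variation of $Fp$ into the elastic term. This only works if $F$ is small. Existence was obtained in this way by Cocu, Pratt and Raous \cite{CPR} for the nonlocal law of Duvaut \cite{Du}, and by Andersson \cite{An} and Rocca and Cocu \cite{RC} for the local law. A bound on $F$ is also imposed in finite dimension (see the review \cite{AK}), and the abstract theory of state-dependent thresholds has a similar restriction \cite{KM,MR}.

For large $F$, Klarbring \cite{Kl} and Martins, Monteiro Marques and Gastaldi \cite{MMG} showed that a smooth load can force the solution to jump. Solutions with jumps were constructed in \cite{MSGM} for a system with two degrees of freedom. The work closest to ours is that of Ballard and Iurlano \cite{BI2}. They allow jumps in the formulation, find an optimal bound on $F$ under which two-dimensional problems have absolutely continuous solutions, and give examples of jumps beyond this bound. To our knowledge, the existence of evolutions for arbitrary $F$ has remained open, even for general finite-dimensional systems. The theory of parametrised solutions of rate-independent systems \cite{EM,MRS} handles jumps, but it relies on a dissipation that controls the velocity. Here the dissipation is the integral of $Fp$ times the slip speed, and it gives no information where $p$ is small.

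The purpose of this paper is to prove the convergence of the incremental scheme, and thus the existence of an evolution, with no bound on $F$. We do so in three cases:
\begin{itemize}
\item the local Signorini--Coulomb law on planar fractures, in dimension two or three;
\item every system with finitely many degrees of freedom;
\item the nonlocal Coulomb law, for any elasticity tensor.
\end{itemize}
In the first case the material is homogeneous and isotropic near the frictional zone, and arbitrary elsewhere. Slip then acts on the pressure through the outer boundary, the heterogeneities and the other fractures, and this coupling is not assumed to be weak. On disjoint immersed fractures, $F$ can be any positive constant. If fractures intersect or reach the boundary, $F$ must vanish near these places; such support conditions are customary for the local law \cite{EJK}. We do not treat the local law on curved interfaces, nor between a compressible body and a rigid obstacle.

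Our passage to the limit resembles that in the analysis of two-phase flows in fractured media by Droniou, Hennicker and Masson \cite{DHM}. Their matrix--fracture law is a monotone function of a jump, with coefficients that depend on the solution. They derive an energy inequality in which the interface term has a sign, and prove strong compactness for the coefficients alone. The jump is left to converge weakly, and Minty's argument identifies the law. The Coulomb law has the same structure, with $Fp$ as the coefficient and the slip velocity as the argument. In \cite{DHM}, however, the coefficients are bounded below, and this is where compactness comes from. The new step here is to obtain compactness from the energy inequality although the coefficient vanishes. We write this inequality on every time interval, relative to a lower envelope of the nearby friction thresholds. A bounded monotone quantity shows that these envelopes change their shape at a bounded number of scales only, and we conclude by induction over these scales. Such counting and stopping-time arguments are familiar from harmonic analysis. For planar fractures, the envelopes come from the comparison principle for the half-Laplacian.

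Section \ref{sec:model} describes the model and the notion of evolution. Section \ref{sec:scheme} introduces the scheme in an abstract setting, together with the envelope property. The main results are stated in Section \ref{sec:conv}, where the variation estimate and the convergence are proved. Section \ref{sec:models} establishes the envelope property for the three models. An appendix collects some facts on the obstacle problem.

\section{Notation and model}\label{sec:model}

\subsection{Geometry}

Let $\Omega$ be a bounded Lipschitz domain of $\R^d$, $d=2,3$. The fracture network is a finite union $\Gamma=\bigcup_{i\in I}\Gamma_i$. Each $\Gamma_i\subset\Omega$ is a Lipschitz domain of a hyperplane $\Pl_i$, and $\Gamma_i\cap\overline\Gamma_j=\emptyset$ for $i\ne j$. The fractures may meet along their boundaries, reach $\partial\Omega$, and cut $\Omega$ into several bodies.

We fix a unit normal $\mathbf n$ on each $\Pl_i$, and give the sign $+$ to the side into which it points. The jump of a displacement $v$ is $\jump v=v^+-v^-$. Its normal and tangential components are $\jump v_n\in\R$ and $\jump v_\tau\in\R^{d-1}$.

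Friction acts inside a set $O=\bigcup_{i\in I}O_i$, where the $O_i\subset\Omega$ are disjoint open sets such that $O_i\cap\Gamma\subset\Gamma_i$. The set $O_i$ may contain immersed tips of $\Gamma_i$.

\subsection{Continuous model and hypotheses}\label{sec:hyp}

Let $e(u)$ be the symmetric gradient of $u$, and $\sigma(u)=\mathbb Ae(u)$ the stress. The unknowns are the displacement $u$, the contact pressure $p$ and the friction force $\tau$. For $t\in(0,T)$, they satisfy
\begin{equation}\label{model}
\left\{
\begin{array}{ll}
-\operatorname{div}\sigma(u)=f&\text{in }\Omega\setminus\overline\Gamma,\\[2pt]
-\sigma(u)^\pm\mathbf n=p\,\mathbf n+\tau+f_\Gamma&\text{on }\Gamma,\\[2pt]
g+\jump u_n\ge0,\quad p\ge0,\quad p\,(g+\jump u_n)=0&\text{on }\Gamma,\\[2pt]
|\tau|\le Fp,\quad \tau\cdot\partial_t\jump u_\tau=-Fp\,|\partial_t\jump u_\tau|&\text{on }\Gamma.
\end{array}\right.
\end{equation}
Here $g$ is the initial aperture, and $f_\Gamma$ is a given force on the fracture walls, for instance a fluid pressure. The medium is clamped on a part $\Gamma_D$ of $\partial\Omega$, and the traction is prescribed on the rest. We set
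\[
V=\{v\in H^1(\Omega\setminus\overline\Gamma)^d:\ v=0\text{ on }\Gamma_D\},
\qquad a(u,v)=\int_{\Omega\setminus\overline\Gamma}\mathbb Ae(u):e(v),
\]
and make the following assumptions.
\begin{itemize}
\item[(H1)] The tensor $\mathbb A$ is bounded, measurable and symmetric, and $a$ is coercive on $V$.
\item[(H2)] In each $O_i$, on each side of $\Pl_i$, the material is isotropic with constant Lam\'e coefficients $\lambda^\pm,\mu^\pm$. They satisfy $\mu^\pm>0$ and $\lambda^++\mu^+=\lambda^-+\mu^->0$. In particular, the two sides may be made of the same material.
\item[(H3)] $F$ is measurable and $F_0\le F\le c_FF_0$ on $\Gamma$, for some constant $c_F$ and some Lipschitz function $F_0\ge0$ with compact support in $O$.
\item[(H4)] $g\ge0$ is measurable, and the extension of $g|_{\Gamma_i}$ by zero is of class $C^2$ on $O_i\cap\Pl_i$.
\item[(H5)] The work of the given forces is $v\mapsto a(\ell(t),v)$, where $\ell:[0,T]\to V$ is Lipschitz. For $v$ supported in $O$, it equals $\int_Of\cdot v+\int_\Gamma f_\Gamma\cdot\jump v$, where $f$ and $f_\Gamma$ are Lipschitz in time with values in $L^\infty(O)^d$ and $L^\infty(\Gamma\cap O)^d$.
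\end{itemize}
Neither $F_0$ nor $c_F$ has to be small. If the $\overline\Gamma_i$ are disjoint subsets of $\Omega$ and $O_i\supset\overline\Gamma_i$, then (H3) holds for every measurable $F$ that lies between two positive constants.

We equip $V$ with the scalar product $a$ and the norm $\|v\|=a(v,v)^{1/2}$. After a change of the time unit, we may assume that $\ell$ is $1$-Lipschitz.

\subsection{Weak formulation}\label{sec:weak}

Let
\[
\K=\{v\in V:\ g+\jump v_n\ge0\text{ a.e.\ on }\Gamma\},\qquad
\Sigma=\{y\in\Gamma:\ F_0(y)>0\},\qquad Bv=\jump v_\tau|_\Sigma .
\]
A pair $x=(t,u)\in[0,T]\times\K$ is an \emph{equilibrium state} if there exists $\tau\in L^2(\Sigma)^{d-1}$ such that
\begin{equation}\label{equil}
a(u-\ell(t),v-u)\ge\int_\Sigma\tau\cdot B(v-u)\qquad\text{for all }v\in\K .
\end{equation}
This is the weak form of the first three lines of \eqref{model}. The force $\tau$ is determined by $x$, and we denote it by $\tau_x$. Proposition \ref{prop:planar} shows that there is a unique $p_x\in L^\infty(\Sigma)$ such that
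\begin{equation}\label{pressure}
a(u-\ell(t),v)=\int_\Sigma\big(p_x\jump v_n+\tau_x\cdot Bv\big)
\quad\text{for all $v\in V$ with $\jump v_n=0$ on }\Gamma\setminus\Sigma,
\end{equation}
and that $p_x\ge0$ and $p_x(g+\jump u_n)=0$ a.e.\ on $\Sigma$. The \emph{friction threshold} is $\Theta_x=Fp_x$. An equilibrium state is \emph{admissible} if $|\tau_x|\le\Theta_x$ a.e.\ on $\Sigma$. For example, the frictionless solution, for which $\tau_x=0$, is admissible.

Since solutions may jump, we describe them as curves in the space of states, as in \cite{MSGM,EM,MRS}.

\begin{definition}[Quasi-static evolution]\label{def:evol}
Let $x_0=(0,u_0)$ be admissible. An evolution starting from $x_0$ consists of a Lipschitz curve $x=(t,u):[0,1]\to[0,T]\times V$ and a closed set $\Nn\subset[0,1]$ containing $0$ and $1$, with the following properties.
\begin{enumerate}
\item The function $t$ is non-decreasing, $x(0)=x_0$ and $t(1)=T$.
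\item The state $x(s)$ is admissible for every $s\in\Nn$.
\item On each connected component of $[0,1]\setminus\Nn$, $t$ is constant and $u$ is affine.
\item Let $\pi(s)=\min(\Nn\cap[s,1])$. For a.e.\ $s\in(0,1)$,
\begin{equation}\label{coulomb}
\tau_{x(\pi(s))}\cdot Bu'(s)=-\Theta_{x(\pi(s))}\,|Bu'(s)|\qquad\text{a.e.\ on }\Sigma .
\end{equation}
\end{enumerate}
\end{definition}

\begin{remark}
The Coulomb law is invariant under increasing changes of time, so on $\Nn$ the definition is \eqref{model} itself. A component $(s_1,s_2)$ of $[0,1]\setminus\Nn$ represents a jump from $u(s_1)$ to $u(s_2)$. There, \eqref{coulomb} is the Coulomb law between the slip increment and the forces after the jump, which is Moreau's convention for solutions of bounded variation \cite{Mo}. No viscosity or regularisation is involved. The definition lets the load pause, on the intervals where $t$ is constant, while the system moves to a new equilibrium. In physical time each pause is a single instant. If there is no pause, then $\Nn=[0,1]$ and $u\circ t^{-1}$ is a continuous solution.
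\end{remark}

\section{The incremental scheme}\label{sec:scheme}

The analysis uses only a few features of the model, which we now isolate.

\begin{definition}[Contact system]
A contact system consists of
\begin{itemize}
\item a separable Hilbert space $(V,a)$, a non-empty closed convex set $\K\subset V$, and a $1$-Lipschitz map $\ell:[0,T]\to V$;
\item a finite measure space $\Sigma$ with $L^2(\Sigma)$ separable, and a compact linear operator $B:V\to L^2(\Sigma)^{d-1}$ such that the image of $V_0=\{v\in V:\K+v=\K\}$ is dense;
\item a non-negative function $\Theta_x\in L^\infty(\Sigma)$ for each equilibrium state $x$.
\end{itemize}
Equilibrium states, admissible states and evolutions are defined as in Section \ref{sec:weak}.
\end{definition}

By \eqref{equil}, $\int_\Sigma\tau\cdot Bv=a(u-\ell(t),v)$ for all $v\in V_0$, so $\tau_x$ is indeed unique. If $\Pi_\K$ is the projection on $\K$ and $B^*$ is the adjoint of $B$, then \eqref{equil} reads
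\begin{equation}\label{proj}
u=\Pi_\K\big(\ell(t)+B^*\tau_x\big).
\end{equation}
The distance between two states is $\dist(x,\tilde x)=|t-\tilde t|+\|u-\tilde u\|$.

Take a subdivision $0=t_0<\dots<t_N=T$ and an admissible state $x_0=(0,u_0)$. The incremental scheme is: for $n=1,\dots,N$, find an admissible state $x_n=(t_n,u_n)$ such that
\begin{equation}\label{scheme}
\tau_{x_n}\cdot B(u_n-u_{n-1})=-\Theta_{x_n}\,|B(u_n-u_{n-1})|\qquad\text{a.e.\ on }\Sigma .
\end{equation}
We write $\Delta u_n=u_n-u_{n-1}$, $\Delta t_n=t_n-t_{n-1}$ and $d_n=\Delta t_n+\|\Delta u_n\|$. The \emph{nodes} of a discrete solution are the numbers $s_n=(d_1+\dots+d_n)/(d_1+\dots+d_N)$, $0\le n\le N$. Its \emph{interpolant} is the piecewise affine curve on $[0,1]$ that takes the value $x_n$ at $s_n$.

\subsection{Properties of the friction threshold}

The following property replaces the smallness of $F$.

\begin{definition}[Lower envelopes]\label{def:env}
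A contact system has lower envelopes with constant $C_0\ge1$ if, for each equilibrium state $x$ and each $r\ge0$, there are a non-negative function $\Theta_x^r\in L^\infty(\Sigma)$ and a number $z_x(r)\in[0,1]$ with the following properties.
\begin{itemize}
\item[(E1)] $\Theta_x^0=\Theta_x$, and $\|\Theta_x\|_{L^\infty(\Sigma)}$ is bounded on bounded sets of states.
\item[(E2)] If $\tilde r\ge r+\dist(x,\tilde x)$, then $\Theta_{\tilde x}^{\tilde r}\le\Theta_x^r$ and $z_{\tilde x}(\tilde r)\le z_x(r)$.
\item[(E3)] For $J=[r_1,r_2]$ with $0\le r_1<r_2$, let $Q_x^J=(\Theta_x^{r_1}-\Theta_x^{r_2})/(r_2-r_1)$. If $J$ and $\tilde J$ are two such intervals contained in $[r,\tilde r]$, then for all $v\in V$,
\begin{align}
\int_\Sigma Q_x^J|Bv|&\le C_0\|v\|,\label{E3a}\\
\int_\Sigma Q_x^J|Bv|&\le C_0\int_\Sigma Q_x^{\tilde J}|Bv|+C_0\big(z_x(r)-z_x(\tilde r)\big)^{1/4}\|v\| .\label{E3b}
\end{align}
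\end{itemize}
\end{definition}

By (E2), $\Theta_x^r$ lies below the threshold of every state within distance $r$ of $x$. Moreover, $\Theta_x^r$ and $z_x(r)$ are non-increasing in $r$, so $Q_x^J\ge0$. In the applications, $z_x(r)$ measures the size of the set $\{\Theta_x^r>0\}$. Inequality \eqref{E3b} says that the rate at which the envelope decreases keeps its shape as long as this size is nearly constant.

\section{Convergence analysis}\label{sec:conv}

The main results of the paper are the next two theorems.

\begin{theorem}[Convergence of the scheme]\label{th:main}
Consider a contact system that has lower envelopes with constant $C_0$, and an admissible state $x_0=(0,u_0)$. For every subdivision, the scheme \eqref{scheme} has a solution. Every solution satisfies
\begin{equation}\label{BV}
\sum_{n=1}^N\|u_n-u_{n-1}\|\le C\big(T+\|u_0-\ell(0)\|\big),
\end{equation}
where $C$ depends only on $C_0$.

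Let $x^l=(t^l,u^l)$, $l\in\mathbb N$, be the interpolants of solutions on subdivisions whose largest step tends to $0$. Let $\tau^l$ and $\Theta^l$ be equal to $\tau_{x^l_n}$ and $\Theta_{x^l_n}$ on $(s^l_{n-1},s^l_n]$. Then there is an evolution $(x,\Nn)$ starting from $x_0$ such that, along a subsequence:
\begin{enumerate}
\item $x^l\to x$ uniformly on $[0,1]$, strongly in $\R\times V$.
\item In $L^2((0,1)\times\Sigma)$, $\Theta^l\to\Theta_{x\circ\pi}$ strongly, while $\tau^l\rightharpoonup\tau_{x\circ\pi}$ and $B(u^l)'\rightharpoonup Bu'$ weakly.
\item For all but countably many $\bar t\in(0,T]$, the discrete displacement $u^l_n$ with $\bar t\in(t^l_{n-1},t^l_n]$ converges in $V$ to $u(s)$, where $s$ is the only parameter such that $t(s)=\bar t$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Existence for arbitrary friction coefficients]\label{th:models}
Under (H1)--(H5), the conclusions of Theorem \ref{th:main} hold for the model \eqref{model}. In particular, every admissible initial state is the starting point of a quasi-static evolution. The same is true, for every bounded friction coefficient $F\ge0$, of the finite-dimensional and nonlocal models of Section \ref{sec:lip}.
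\end{theorem}

Theorem \ref{th:models} follows from Theorem \ref{th:main} and Propositions \ref{prop:lip} and \ref{prop:planar}. In the rest of this section the assumptions of Theorem \ref{th:main} are in force. The notation $b_1\lesssim b_2$ means that $b_1\le Cb_2$, with $C$ depending only on $C_0$.

\subsection{Preliminary estimates}

\begin{lemma}[Compactness of admissible states]\label{lem:closed}
Let $(x_l)$ be equilibrium states that converge to $x$, with $(\tau_{x_l})$ bounded in $L^2$. Then $x$ is an equilibrium state, $\tau_{x_l}\rightharpoonup\tau_x$ weakly in $L^2$, and $\Theta_{x_l}\to\Theta_x$ strongly in $L^2$. If the $x_l$ are admissible, so is $x$. Moreover, every bounded set of admissible states is relatively compact.
\end{lemma}

\begin{proof}
Since $B^*$ is compact, \eqref{proj} passes to the limit along any weakly convergent subsequence of $(\tau_{x_l})$. The uniqueness of $\tau_x$ then gives the first two claims.

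Let $\delta=\dist(x_l,x)$, which we may assume positive. By (E2), $\Theta_{x_l}\ge\Theta_x^\delta$ and $\Theta_x\ge\Theta_{x_l}^\delta$. Hence $|\Theta_{x_l}-\Theta_x|\le\delta\,(Q_x^{[0,\delta]}+Q_{x_l}^{[0,\delta]})$. By \eqref{E3a}, for every $v\in V$,
\[
\int_\Sigma|\Theta_{x_l}-\Theta_x|\le2C_0\delta\|v\|+\|\Theta_{x_l}-\Theta_x\|_{L^\infty}\big\|1-|Bv|\big\|_{L^1}.
\]
The range of $B$ is dense, and the thresholds are bounded by (E1). They thus converge in $L^1$, and then in $L^2$. The convex inequality $|\tau_{x_l}|\le\Theta_{x_l}$ passes to the weak limit.

Finally, on a bounded set of admissible states, $\tau_x$ is bounded in $L^2$ by (E1). Relative compactness follows from \eqref{proj}.
\end{proof}

The solvability of one step follows from the usual fixed point argument on the threshold, as in \cite{NJH}.

\begin{lemma}[Existence of discrete solutions]\label{lem:exist}
The scheme \eqref{scheme} has a solution. Every solution satisfies, for all $i$ and $j$,
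\begin{equation}\label{diam}
\dist(x_i,x_j)\le R:=4T+2\|u_0-\ell(0)\| .
\end{equation}
\end{lemma}

\begin{proof}
Given $u_{n-1}\in\K$ and a non-negative $\vartheta\in L^2(\Sigma)$, let $u_\vartheta$ be the minimiser over $\K$ of
\[
v\mapsto\tfrac12\|v-\ell(t_n)\|^2+\int_\Sigma\vartheta\,|B(v-u_{n-1})| .
\]
The integral is a continuous convex function of $Bv$, so the sum and chain rules for subdifferentials apply. They show that $(t_n,u_\vartheta)$ is an equilibrium state, whose friction force satisfies $|\tau|\le\vartheta$ and $\tau\cdot B(u_\vartheta-u_{n-1})=-\vartheta|B(u_\vartheta-u_{n-1})|$.

By minimality, $\|u_\vartheta-\ell(t_n)\|\le\|u_{n-1}-\ell(t_n)\|$. Thus (E1) gives $\Theta_{(t_n,u_\vartheta)}\le c$, with $c$ independent of $\vartheta$. Adding the optimality conditions for $\vartheta$ and $\tilde\vartheta$ yields
\[
\|u_\vartheta-u_{\tilde\vartheta}\|^2\le\int_\Sigma(\vartheta-\tilde\vartheta)\big(|B(u_{\tilde\vartheta}-u_{n-1})|-|B(u_\vartheta-u_{n-1})|\big).
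\]
As $B$ is compact, $u_{\tilde\vartheta}\to u_\vartheta$ in $V$ when $\tilde\vartheta\rightharpoonup\vartheta$ in $L^2$. The set $\{0\le\vartheta\le c\}$ is convex, and it is compact and metrisable for the weak topology. By Lemma \ref{lem:closed}, $\vartheta\mapsto\Theta_{(t_n,u_\vartheta)}$ is a weakly continuous map of this set into itself. The Schauder--Tychonoff theorem provides a fixed point, which solves \eqref{scheme}.

For any solution, \eqref{equil} with $v=u_{n-1}$ gives
\begin{equation}\label{onestep}
a(u_n-\ell(t_n),\Delta u_n)+\int_\Sigma\Theta_{x_n}|B\Delta u_n|\le0 .
\end{equation}
Hence $\|u_n-\ell(t_n)\|\le\|u_{n-1}-\ell(t_n)\|\le\|u_{n-1}-\ell(t_{n-1})\|+\Delta t_n$, and \eqref{diam} follows.
\end{proof}

We now fix a solution $(x_n)_{0\le n\le N}$ of the scheme. For $i\le j$, $n\ge1$ and $r>0$, let
\[
\delta(i,j)=\max_{i\le n\le j}\dist(x_i,x_n),
\qquad
D_n(r)=d_n^2+\int_\Sigma(\Theta_{x_n}-\Theta_{x_n}^r)\,|B\Delta u_n| .
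\]
The quantity $D_n(r)$ is the part of the dissipation of step $n$ that is seen at scale $r$. It is non-decreasing in $r$.

\begin{lemma}[Energy estimates]\label{lem:energy}
Let $i<j$, $\delta=\delta(i,j)$ and $r\ge\delta$. Then
\begin{multline}\label{energy}
\frac12\|u_j-u_i\|^2+\sum_{n=i+1}^j\Big(\frac12\|\Delta u_n\|^2+\int_\Sigma(\Theta_{x_n}-\Theta_{x_i}^r)|B\Delta u_n|\Big)\\
\le r\int_\Sigma Q_{x_i}^{[0,r]}\,|B(u_j-u_i)|+2\delta\,(t_j-t_i),
\end{multline}
and all the terms on the left are non-negative. Consequently,
\begin{equation}\label{energy2}
\sum_{n=i+1}^jD_n(r)\lesssim r\delta .
\end{equation}
\end{lemma}

\begin{proof}
Write $\ell_n=\ell(t_n)$. Since $x_i$ is admissible, \eqref{equil} with $v=u_j$ gives
\[
-a(u_i-\ell_i,u_j-u_i)\le\int_\Sigma\Theta_{x_i}|B(u_j-u_i)| .
\]
Add \eqref{onestep} for $n=i+1,\dots,j$. With all sums taken over this range,
\[
\sum_na(u_n-u_i,\Delta u_n)+\sum_n\int_\Sigma\Theta_{x_n}|B\Delta u_n|
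\le\int_\Sigma\Theta_{x_i}|B(u_j-u_i)|+\sum_na(\ell_n-\ell_i,\Delta u_n).
\]
The first sum equals $\frac12\|u_j-u_i\|^2+\frac12\sum_n\|\Delta u_n\|^2$. By summation by parts, the last one equals $\sum_na(\ell_n-\ell_{n-1},u_j-u_{n-1})$, which is at most $2\delta(t_j-t_i)$. Since $\Theta_{x_i}^r\ge0$, the triangle inequality gives
\[
-\sum_n\int_\Sigma\Theta_{x_i}^r|B\Delta u_n|\le-\int_\Sigma\Theta_{x_i}^r|B(u_j-u_i)| .
\]
Adding this to the previous inequality proves \eqref{energy}. The terms on the left are non-negative by (E2).

By (E2) again, $\Theta_{x_n}^r\ge\Theta_{x_i}^{2r}$ for $i<n\le j$. Apply \eqref{energy} with $2r$ in place of $r$. By \eqref{E3a} and $d_n^2\le2\|\Delta u_n\|^2+2\Delta t_n^2$, we get $\sum_nD_n(r)\le8C_0r\delta+10\delta^2$.
\end{proof}

\subsection{Estimate on the variation}

We first define the scales at which the envelopes may change their shape. Let
\[
M=\lceil(16C_0)^4\rceil,\qquad K=256\,C_0,\qquad\Lambda=K^M .
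\]
For an equilibrium state $x$, set $\rho_0(x)=R$ and
\[
\rho_m(x)=\sup\big(\{0\}\cup\{r\in[0,R]:\ z_x(r)>m/M\}\big),\qquad m=1,\dots,M .
\]
Then $R=\rho_0\ge\rho_1\ge\dots\ge\rho_M=0$. By (E2), each $\rho_m$ is $1$-Lipschitz. Since $z_x$ is non-increasing,
\begin{equation}\label{gap}
\rho_{m+1}(x)<r\le\tilde r<\rho_m(x)\quad\Longrightarrow\quad z_x(r)-z_x(\tilde r)\le1/M .
\end{equation}
The \emph{cost} of step $n$ at level $m$ is
\[
c_n^m=\Delta t_n+\frac{D_n(r_n^m)}{r_n^m},\qquad\text{where }r_n^m=\rho_m(x_n)+d_n>0 .
\]
From \eqref{E3a} and $\rho_M=0$, we have
\begin{equation}\label{costbounds}
c_n^m\le(2+C_0)\,d_n\qquad\text{and}\qquad c_n^M\ge d_n .
\end{equation}
The total cost at level $0$ is bounded by the energy estimate, and the total cost at level $M$ bounds the variation. The next lemma allows us to pass from one level to the next. It states that any motion much larger than $\rho_{m+1}$ is paid for by the levels $0,\dots,m$.

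\begin{lemma}[Cost of a displacement]\label{lem:cost}
Let $0\le m<M$ and $i<j$. If $\delta(i,j)\ge\Lambda\rho_{m+1}(x_i)$, then
\[
\delta(i,j)\lesssim\sum_{k=0}^m\ \sum_{n=i+1}^jc_n^k .
\]
\end{lemma}

\begin{proof}
Let $\delta=\delta(i,j)\in(0,R]$. The $M$ open intervals $(\delta K^{-q-1},\delta K^{-q})$, $0\le q<M$, are disjoint. One of them, say $(\gamma/K,\gamma)$, therefore contains none of the numbers $\rho_1(x_i),\dots,\rho_{M-1}(x_i)$. Let $k$ be the largest index such that $\rho:=\rho_k(x_i)\ge\gamma$. Then
\[
\rho_{k+1}(x_i)\le\gamma/K,
\]
and $k\le m$ because $\rho_{m+1}(x_i)\le\delta/\Lambda<\gamma$.

Let $j_1\in(i,j]$ be the first index such that $\delta_1:=\dist(x_i,x_{j_1})\ge\gamma/8$. Note that $\delta_1=\delta(i,j_1)$. Since $\delta\le\Lambda\gamma$, it is enough to prove that
\begin{equation}\label{toprove}
\gamma\lesssim c:=\sum_{n=i+1}^{j_1}c_n^k .
\end{equation}

\emph{Case $\delta_1>\rho/4$.} We have $\dist(x_i,x_{j_1-1})<\gamma/8\le\rho/8$, so $d_{j_1}\ge\rho/8$. The Lipschitz continuity of $\rho_k$ gives $r_{j_1}^k\le9\rho/8+2d_{j_1}\le11d_{j_1}$. Hence $c\ge d_{j_1}^2/r_{j_1}^k\ge\gamma/88$.

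\emph{Case $\delta_1\le\rho/4$.} Let $v=u_{j_1}-u_i$, $\varepsilon=16/K$ and $\tilde J=[\rho/4,\rho/2]$. We split
\[
Q_{x_i}^{[0,\delta_1]}=\varepsilon\,Q_{x_i}^{[0,\varepsilon\delta_1]}+(1-\varepsilon)\,Q_{x_i}^{[\varepsilon\delta_1,\delta_1]} .
\]
The intervals $[\varepsilon\delta_1,\delta_1]$ and $\tilde J$ both lie in $[\varepsilon\delta_1,\rho/2]$. Since $\varepsilon\delta_1\ge2\gamma/K>\rho_{k+1}(x_i)$, \eqref{gap} shows that $z_{x_i}$ varies by at most $1/M$ on this interval. By \eqref{E3a}, \eqref{E3b} and the choice of $K$ and $M$,
\begin{equation}\label{shape}
\int_\Sigma Q_{x_i}^{[0,\delta_1]}|Bv|\le C_0(\varepsilon+M^{-1/4})\,\delta_1+C_0\int_\Sigma Q_{x_i}^{\tilde J}|Bv|
\le\frac{\delta_1}8+C_0\int_\Sigma Q_{x_i}^{\tilde J}|Bv| .
\end{equation}
For $i<n\le j_1$ we have $\dist(x_i,x_n)\le\rho/4$ and $d_n\le\rho/2$, so that $3\rho/4\le r_n^k\le2\rho$. By (E2), $\Theta_{x_i}^{\rho/4}\le\Theta_{x_n}$ and $\Theta_{x_n}^{r_n^k}\le\Theta_{x_i}^{\rho/2}$. Therefore
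\[
Q_{x_i}^{\tilde J}\le\frac8{r_n^k}\Big(\Theta_{x_n}-\Theta_{x_n}^{r_n^k}\Big).
\]
Since $|Bv|\le\sum_{n=i+1}^{j_1}|B\Delta u_n|$, the last integral in \eqref{shape} is at most $8c$. We insert this in \eqref{energy}, written between $i$ and $j_1$ with $r=\delta_1$. Using $t_{j_1}-t_i\le\min(c,\delta_1)$, we find
\[
\delta_1^2\le2\|v\|^2+2(t_{j_1}-t_i)^2\le\tfrac12\delta_1^2+(32C_0+10)\,\delta_1c .
\]
Thus $\gamma\le8\delta_1\lesssim c$, which is \eqref{toprove}.
\end{proof}

\begin{lemma}[Estimate on the variation]\label{lem:BV}
We have $\sum_{n=1}^Nd_n\lesssim R$.
\end{lemma}

\begin{proof}
Let $A_m=\sum_{n=1}^Nc_n^m$. By \eqref{diam}, $R\le r_n^0\le2R$, so \eqref{energy2} gives
\[
A_0\le T+R^{-1}\sum_{n=1}^ND_n(2R)\lesssim R .
\]
We claim that
\begin{equation}\label{induction}
A_{m+1}\lesssim R+A_0+\dots+A_m\qquad\text{for }0\le m<M .
\end{equation}
As $M$ depends only on $C_0$, this yields $A_M\lesssim R$, and the lemma follows from \eqref{costbounds}.

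Fix $m$ and write $\bar\rho_n=\rho_{m+1}(x_n)$. We cut $\{1,\dots,N\}$ into consecutive blocks $(i,j]$, starting from $i=0$. Given $i<N$, let $j$ be the first index larger than $i$ such that
\[
\text{(I)}\ \ \dist(x_i,x_j)\ge\Lambda\bar\rho_i,\qquad\text{or}\qquad
\text{(II)}\ \ \bar\rho_j\le\bar\rho_i/2,\qquad\text{or}\qquad
\text{(III)}\ \ j=N .
\]
The type of the block is the first of these three conditions that holds. If $\bar\rho_i=0$, the block is a single step of type I.

For $i<n<j$, neither (I) nor (II) holds at $n$, so $\bar\rho_i/2\le r_n^{m+1}\le4\Lambda\bar\rho_i$. If there are such indices, \eqref{energy2} between $i$ and $j-1$ gives
\[
\sum_{i<n<j}\frac{D_n(r_n^{m+1})}{r_n^{m+1}}\le\frac2{\bar\rho_i}\sum_{i<n<j}D_n(4\Lambda\bar\rho_i)\lesssim\bar\rho_i .
\]
For the last step of the block, we use \eqref{costbounds} and $d_j\le2\delta(i,j)$. Since $t_j-t_i\le\delta(i,j)$, every block satisfies
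\begin{equation}\label{block}
\sum_{n=i+1}^jc_n^{m+1}\lesssim\bar\rho_i+\delta(i,j).
\end{equation}

On a block of type I, the right-hand side of \eqref{block} is at most $2\delta(i,j)$, and Lemma \ref{lem:cost} applies. The blocks are disjoint, so
\[
\sum_{\text{type I}}\delta(i,j)\lesssim A_0+\dots+A_m .
\]
On the other blocks $\delta(i,j)<\Lambda\bar\rho_i$, so the right-hand side of \eqref{block} is $\lesssim\bar\rho_i$. There is at most one block of type III, and $\bar\rho_i\le R$ for it. On a block of type II, $\bar\rho_i\le2(\bar\rho_i-\bar\rho_j)$. The differences $\bar\rho_i-\bar\rho_j$ telescope over all the blocks, and $|\bar\rho_i-\bar\rho_j|\le\delta(i,j)\le R$ on each of them. Hence
\[
\sum_{\text{type II}}(\bar\rho_i-\bar\rho_j)\le2R+\sum_{\text{type I}}\delta(i,j).
\]
Summing \eqref{block} over all the blocks now gives \eqref{induction}.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

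Lemmas \ref{lem:exist} and \ref{lem:BV} give the existence of discrete solutions and the estimate \eqref{BV}. It remains to pass to the limit.

\paragraph*{First step:} convergence of the curves.

By Lemma \ref{lem:BV}, the interpolants $x^l$ are uniformly Lipschitz. By \eqref{diam} and Lemma \ref{lem:closed}, they take their values in the closed convex hull of a fixed compact set, which is compact. The Arzel\`a--Ascoli theorem gives a subsequence such that $x^l\to x$ uniformly, with $x$ Lipschitz. Then $(u^l)'\rightharpoonup u'$ weakly in $L^2(0,1;V)$. Extracting again, we may assume that the sets of nodes $\Nn^l$ converge to a closed set $\Nn$ in the Hausdorff distance.

Item 1 of Definition \ref{def:evol} is clear. Each point of $\Nn$ is a limit of nodes, so item 2 follows from Lemma \ref{lem:closed}. A compact interval that does not meet $\Nn$ lies between two consecutive nodes when $l$ is large. On such an interval, $u^l$ is affine and $t^l$ varies by at most one time step. This proves item 3.

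\paragraph*{Second step:} convergence of the coefficient and of the forces.

Let $\pi^l(s)=\min(\Nn^l\cap[s,1])$, so that $\tau^l=\tau_{x^l\circ\pi^l}$ and $\Theta^l=\Theta_{x^l\circ\pi^l}$. Every limit point of $(\pi^l(s))_l$ belongs to $\Nn\cap[s,1]$, hence $\liminf\pi^l(s)\ge\pi(s)$.

Assume that $s<1$ is not the left end of a component of $[0,1]\setminus\Nn$. Then $\pi(s)=\inf(\Nn\cap(s,1])$. Each point of $\Nn\cap(s,1]$ is a limit of nodes larger than $s$, so $\limsup\pi^l(s)\le\pi(s)$. Thus $\pi^l\to\pi$ outside a countable set.

By Lemma \ref{lem:closed}, for a.e.\ $s$ we have $\Theta^l(s)\to\Theta_{x(\pi(s))}$ strongly and $\tau^l(s)\rightharpoonup\tau_{x(\pi(s))}$ weakly in $L^2(\Sigma)$. These functions are uniformly bounded by (E1). Dominated convergence gives assertion 2 of the theorem. Since $B^*$ is compact, it also gives
\begin{equation}\label{Bstar}
B^*\tau^l\to B^*\tau_{x\circ\pi}\qquad\text{strongly in }L^2(0,1;V).
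\end{equation}

\paragraph*{Third step:} identification of the friction law.

We use Minty's argument, in the form it takes for a subdifferential. By \eqref{scheme},
\[
\int_0^1\!\!\int_\Sigma\Theta^l\,|B(u^l)'|+\int_0^1a\big(B^*\tau^l,(u^l)'\big)=0 .
\]
The second term converges by \eqref{Bstar}. In the first one, the strong convergence of the coefficient allows us to replace $\Theta^l$ by $\Theta_{x\circ\pi}$, with an error that tends to $0$. The resulting functional of $(u^l)'$ is convex and continuous, hence weakly lower semi-continuous. Therefore
\[
\int_0^1\!\!\int_\Sigma\big(\Theta_{x\circ\pi}|Bu'|+\tau_{x\circ\pi}\cdot Bu'\big)\le0 .
\]
The integrand is non-negative because the states $x(\pi(s))$ are admissible. It thus vanishes a.e., which is \eqref{coulomb}.

Finally, let $\bar t\in(t^l_{n-1},t^l_n]$, with $n$ depending on $l$. Every limit point $s$ of the nodes $s^l_n$ satisfies $t(s)=\bar t$. For all but countably many $\bar t$, this equation has only one solution. Assertion 3 then follows from assertion 1. \qed

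\section{Lower envelopes for three contact models}\label{sec:models}

\subsection{Finite-dimensional systems and nonlocal friction}\label{sec:lip}

In a \emph{finite-dimensional system}, $V$ has finite dimension and $a$ is given by any symmetric positive definite stiffness matrix. The set $\Sigma$ is a finite set of contact nodes, with the counting measure. The relative displacements at the nodes are given by a surjective linear map $v\mapsto(\jump v_n,Bv)\in(\R\times\R^{d-1})^\Sigma$, and $\K=\{v:g+\jump v_n\ge0\}$. Finite element discretisations with nodal contact conditions are of this form. Let $\omega_y\in V$ have relative displacement $(1,0)$ at the node $y$, and zero at the other nodes. The contact pressure at $y$ is then $a(u-\ell(t),\omega_y)\ge0$, so
\begin{equation}\label{liptheta}
\Theta_x(y)=F(y)\,\big|a(u-\ell(t),\omega_y)\big| .
\end{equation}

In the \emph{nonlocal model} \cite{Du,CPR}, a Lipschitz body without fractures satisfies (H1), and a $C^{1,1}$ open part $\Sigma$ of $\partial\Omega\setminus\overline\Gamma_D$ faces a rigid obstacle. The jump is replaced by the trace, and $\mathbf n$ is the inward normal. The operator $B$ is compact by the trace theorem, and $B(V_0)$ contains all compactly supported Lipschitz tangential fields. The pressure in the friction law is replaced by a local average. The threshold is thus again given by \eqref{liptheta}, where $(\omega_y)_{y\in\Sigma}$ is a bounded measurable family in $V$ whose traces are the averaging kernels multiplied by $\mathbf n$.

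In both cases, if $F$ is bounded, $x\mapsto\Theta_x$ is Lipschitz with values in $L^\infty(\Sigma)$.

\begin{proposition}\label{prop:lip}
If $\|\Theta_x-\Theta_{\tilde x}\|_{L^\infty(\Sigma)}\le L\dist(x,\tilde x)$ for some constant $L$ and all equilibrium states, then the contact system has lower envelopes.
\end{proposition}

\begin{proof}
Let $A_x^r=\{\Theta_x>Lr\}$, and set $\Theta_x^r=(\Theta_x-Lr)^+$ and $z_x(r)=|A_x^r|/|\Sigma|$. Properties (E1) and (E2) are immediate. If $J\subset[r,\tilde r]$, then $L\mathbf 1_{A_x^{\tilde r}}\le Q_x^J\le L\mathbf 1_{A_x^r}$. Hence $\|Q_x^J\|_{L^2}\le L|\Sigma|^{1/2}$ and
\[
\|Q_x^J-Q_x^{\tilde J}\|_{L^2}\le L|\Sigma|^{1/2}\big(z_x(r)-z_x(\tilde r)\big)^{1/2}.
\]
Property (E3) follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Planar fractures}

For the local law, the pressure typically vanishes like a square root at the moving edge of the contact zone. One cannot expect it to be a Lipschitz function of the state in $L^\infty$. We show instead that it is the multiplier of a scalar obstacle problem whose \emph{data} have this property.

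\begin{proposition}\label{prop:planar}
Assume (H1)--(H5). For each equilibrium state $x$, there is a unique $p_x\in L^\infty(\Sigma)$ satisfying \eqref{pressure}. Moreover, $p_x\ge0$ and $p_x(g+\jump u_n)=0$. With $\Theta_x=Fp_x$, the model is a contact system that has lower envelopes.
\end{proposition}

We work on one fracture $\Gamma_i$ that meets $\Sigma$, in coordinates such that $\Pl=\Pl_i=\{y_d=0\}$ and $\mathbf n=e_d$. In this section, $C$ denotes constants that depend on the data but not on the state. Let $S=\operatorname{supp}F_0\cap O_i\cap\Pl$, which is compact. Choose relatively open subsets $U$ and $U_1$ of $\Pl$ such that
\[
S\subset U\Subset U_1\Subset O_i\cap\Pl .
\]
Let $\chi\in C_c^\infty(O_i;[0,1])$ be equal to $1$ in a neighbourhood of $\overline U_1$ in $\R^d$. Let $\zeta\in C_c^\infty(U_1;[0,1])$ be equal to $1$ in a neighbourhood of $\overline U$ in $\Pl$. We set
\[
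U_0=U\cap\Gamma_i,\qquad X=\{\varphi\in H^{1/2}(\Pl):\ \varphi=0\text{ a.e.\ outside }U_0\}.
\]
With the Poisson ratios $\nu^\pm=\lambda^\pm/(2(\lambda^\pm+\mu^\pm))<1/2$, define
\[
\frac1\alpha=\frac{1-\nu^+}{\mu^+}+\frac{1-\nu^-}{\mu^-},\qquad
\E(w,\varphi)=\alpha\big\langle(-\Delta)^{1/2}w,\varphi\big\rangle\quad\text{for }w,\varphi\in H^{1/2}(\Pl).
\]
The properties of $\E$ that we use are recalled in the appendix.

For an equilibrium state $x=(t,u)$, the localised opening is $W_x=\chi\,(g+\jump u_n)\in H^{1/2}(\Pl)$. It is non-negative and vanishes a.e.\ outside $\Gamma_i$.

\begin{lemma}[Reduction to the fracture plane]\label{lem:reduction}
For each $\varphi\in H^{1/2}(\Pl)$ that vanishes outside $U_1\cap\Gamma_i$, there is $v_\varphi\in V$, supported in $O_i$, such that $\jump{v_\varphi}=\varphi\,\mathbf n$ and
\begin{equation}\label{reduction}
a(u-\ell(t),v_\varphi)=\E(W_x,\varphi)+\int_{U_1}k_x\varphi
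\end{equation}
for all equilibrium states $x=(t,u)$. The function $k_x$ does not depend on $\varphi$, and
\[
\|k_x\|_{L^\infty(U_1)}\le C(1+\|u\|),\qquad\|k_x-k_{\tilde x}\|_{L^\infty(U_1)}\le C\dist(x,\tilde x).
\]
\end{lemma}

\begin{proof}
We use the classical Boussinesq solution for a normal load on a half-space. For $y_d>0$, let
\[
G(y)=-\alpha c_d\int_\Pl\frac{y-\tilde y}{|y-\tilde y|^d}\,\varphi(\tilde y)\dd\tilde y,
\]
where $c_d$ is the normalising constant of the Poisson kernel. Then $G$ is the gradient of a harmonic function, and $-G_d$ is the harmonic extension of $\alpha\varphi$. With the coefficients of the upper side, define $\Phi$ by
\[
2\mu\,\Phi_j=(1-2\nu)G_j+y_d\partial_dG_j\quad(j<d),\qquad
2\mu\,\Phi_d=-2(1-\nu)G_d+y_d\partial_dG_d .
\]
For $j,k<d$, a direct computation gives
\begin{gather*}
\sigma_{jk}(\Phi)=y_d\partial_d\partial_kG_j+(1-2\nu)\partial_kG_j-2\nu\,\delta_{jk}\,\partial_dG_d,\\
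\sigma_{jd}(\Phi)=y_d\partial_d^2G_j,\qquad\sigma_{dd}(\Phi)=y_d\partial_d^2G_d-\partial_dG_d .
\end{gather*}
Hence $\operatorname{div}\sigma(\Phi)=0$, and on $\Pl$,
\[
-\sigma(\Phi)\mathbf n=\alpha\big((-\Delta)^{1/2}\varphi\big)\mathbf n,\qquad
\Phi_j=\frac{G_j}{2(\lambda+\mu)},\qquad\Phi_d=\frac{1-\nu}\mu\,\alpha\varphi .
\]
For $y_d<0$, let $\Phi$ be the mirror image of the field built in the same way with $\lambda^-$ and $\mu^-$. By (H2) and the choice of $\alpha$, we have $\jump\Phi=\varphi\,\mathbf n$. Moreover, for every $\psi\in H^1(\R^d\setminus\Pl)^d$ with bounded support,
\begin{equation}\label{green}
\int_{\R^d\setminus\Pl}\sigma(\Phi):\nabla\psi=\E(\varphi,\jump\psi_n).
\end{equation}
These identities are first obtained for smooth $\varphi$. They extend by density, because Plancherel's theorem bounds the $H^1$ norm of $\Phi$ on $\{0<|y_d|<c\}$ by $C_c\|\varphi\|_{H^{1/2}}$.

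Set $v_\varphi=\chi\Phi$, which belongs to $V$. The symmetry of $\mathbb A$ and \eqref{green} with $\psi=\chi u$ give
\begin{align*}
a(u-\ell(t),v_\varphi)-\E(W_x,\varphi)
={}&\int_{O_i\setminus\Pl}\big(\sigma(u):(\Phi\otimes\nabla\chi)-\sigma(\Phi):(u\otimes\nabla\chi)\big)\\
&-\int_{O_i}\chi f\cdot\Phi-\int_{\Gamma_i}(f_\Gamma\cdot\mathbf n)\varphi-\E(\chi g,\varphi).
\end{align*}
On each closed half-space, $\Phi$ is the convolution of $\varphi$ with a kernel that is smooth away from $0$ and homogeneous of degree $1-d$. Hence $\|\Phi\|_{L^1(O_i)}\le C\|\varphi\|_{L^1}$. Since $\operatorname{supp}\nabla\chi$ is at a positive distance from $U_1$, we also have $|\Phi|+|\nabla\Phi|\le C\|\varphi\|_{L^1}$ on this set. Finally, $(-\Delta)^{1/2}(\chi g)$ is bounded by (H4).

The right-hand side is therefore affine in $(u,f,f_\Gamma)$, and bounded by
\[
C\big(1+\|u\|+\|f\|_{L^\infty}+\|f_\Gamma\|_{L^\infty}\big)\|\varphi\|_{L^1}.
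\]
Fubini's theorem writes it as $\int k_x\varphi$, and the bounds on $k_x$ follow from (H5).
\end{proof}

If $\varphi$ is as in the lemma and $W_x+\varphi\ge0$, then $u+v_\varphi\in\K$ and $Bv_\varphi=0$. So \eqref{equil} gives
\begin{equation}\label{scalarVI}
\E(W_x,\varphi)+\int_{U_1}k_x\varphi\ge0 .
\end{equation}
The friction force does not appear in this inequality.

\begin{lemma}[Uniform estimate on the opening]\label{lem:sup}
For all equilibrium states, $\|\zeta(W_x-W_{\tilde x})\|_{L^\infty}\le C\dist(x,\tilde x)$.
\end{lemma}

\begin{proof}
Let $Y$ be the harmonic extension of $W_x-W_{\tilde x}$ to $\{y_d>0\}$, and let $c=\|k_x-k_{\tilde x}\|_{L^\infty}/\alpha$. Take $\varepsilon>0$ and a non-negative $\psi\in C_c^\infty(\R^d\setminus(\Pl\setminus U_1))$. Let $\varphi$ be the trace on $\Pl$ of $\Psi=\psi\min(Y^+/\varepsilon,1)$.

Since $W_{\tilde x}\ge0$, we have $0\le\varphi\le\varepsilon^{-1}\|\psi\|_{L^\infty}W_x$. We can thus use a small negative multiple of $\varphi$ in \eqref{scalarVI} for $x$, and $\varphi$ itself in \eqref{scalarVI} for $\tilde x$. This gives
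\[
\alpha\int_{\{y_d>0\}}\nabla Y\cdot\nabla\Psi=\E(W_x-W_{\tilde x},\varphi)\le\alpha c\int_\Pl\psi .
\]
Drop the non-negative term in which the derivative falls on $\min(Y^+/\varepsilon,1)$, and let $\varepsilon\to0$. We obtain
\[
\int_{\{y_d>0\}}\nabla(Y^++cy_d)\cdot\nabla\psi\le0 .
\]
The even extension of $Y^++cy_d$ is therefore subharmonic in $\R^d\setminus(\Pl\setminus U_1)$. Apply the mean value inequality on balls of a fixed radius centred near $\operatorname{supp}\zeta$. It shows that $Y^+\le C(\|W_x-W_{\tilde x}\|_{L^2}+c)\le C\dist(x,\tilde x)$ near this set. We conclude by exchanging $x$ and $\tilde x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:planar}]
The operator $B$ is compact because $v\mapsto\chi\jump v$ is bounded from $V$ to $H^{1/2}(\Pl)^d$. The space $V_0$ contains all fields without normal jump, so $B(V_0)\supset C_c^\infty(\Sigma)^{d-1}$.

\medskip
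\noindent\textbf{First step:} the contact pressure.

Let $e_x=\zeta W_x$. The function $(1-\zeta)W_x$ vanishes within a fixed distance of $U$. Its half-Laplacian is thus bounded on $U$ by $C\|W_x\|_{L^2}$, and it depends linearly on $W_x$. On $U_0$, set $h_x=k_x+\alpha(-\Delta)^{1/2}((1-\zeta)W_x)$. By \eqref{reduction},
\begin{equation}\label{reduction2}
a(u-\ell(t),v_\varphi)=\E(e_x,\varphi)+\int_{U_0}h_x\varphi\qquad\text{for all }\varphi\in X .
\end{equation}
Lemmas \ref{lem:reduction} and \ref{lem:sup} provide a constant $L>0$ such that
\begin{equation}\label{lipdata}
\|h_x\|_{L^\infty}\le L(1+\|u\|),\qquad
\|e_x-e_{\tilde x}\|_{L^\infty}+\|h_x-h_{\tilde x}\|_{L^\infty}\le L\dist(x,\tilde x).
\end{equation}
By \eqref{scalarVI}, $e_x$ is the solution $W[e_x,h_x]$ of the obstacle problem of Lemma \ref{lem:obstacle}. Let $p_x=P[e_x,h_x]$ be its multiplier. It is bounded and non-negative, and $p_x(g+\jump u_n)=p_xe_x=0$ on $U_0$. By \eqref{reduction2}, $a(u-\ell(t),v_\varphi)=\int_{U_0}p_x\varphi$ for all $\varphi\in X$.

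A test function in \eqref{pressure} is the sum of such fields $v_\varphi$, one for each fracture, and of an element of $V_0$. This proves \eqref{pressure}. Uniqueness follows by taking $\varphi\in C_c^\infty(\Sigma)$.

\medskip
\noindent\textbf{Second step:} definition of the envelopes.

Choose $\kappa\in C_c^\infty(U)$ with $\kappa=1$ on $S$. Choose a non-negative $\beta\in C_c^\infty(\Pl)$ such that $\kappa\beta=0$ and $\beta=1$ on $\operatorname{supp}\zeta\setminus U$. For $r\ge0$, we open the fracture outside $U_0$ and decrease the compression inside:
\[
W_x^r=W[e_x+Lr\beta,\,h_x-Lr],\qquad P_x^r=P[e_x+Lr\beta,\,h_x-Lr],\qquad\Theta_x^r=FP_x^r .
\]
The functions $e_x$ vanish outside $\Gamma_i$. So \eqref{lipdata} gives $|e_x-e_{\tilde x}|\le L\dist(x,\tilde x)\beta$ a.e.\ outside $U_0$. By the comparison principle of Lemma \ref{lem:obstacle},
\begin{equation}\label{nested}
\tilde r\ge r+\dist(x,\tilde x)\quad\Longrightarrow\quad W_{\tilde x}^{\tilde r}\ge W_x^r\ \text{ and }\ P_{\tilde x}^{\tilde r}\le P_x^r .
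\end{equation}

We measure the contact set $A_x^r=\{P_x^r>0\}$ by a quantity of capacitary type. For a measurable set $A\subset U_0$, let $\Mm(A)$ be the set of pairs $(q,w)\in L^2(U_0)\times(\beta+X)$ such that $q\ge0$, $w\ge0$, $q=0$ outside $A$, and
\begin{equation}\label{pairs}
\E(w,\varphi)=\int_{U_0}(1-q)\varphi\qquad\text{for all }\varphi\in X .
\end{equation}
Let $b\in\beta+X$ solve \eqref{pairs} with $q=0$. It is non-zero, and testing with its negative part shows that $b\ge0$. Thus $(0,b)\in\Mm(A)$ for every $A$. We define
\[
z_x(r)=1-\inf_{(q,w)\in\Mm(A_x^r)}\frac{\|w\|_{L^2}^2}{\|b\|_{L^2}^2}\in[0,1].
\]
Since $\Mm(A)$ increases with $A$, (E2) follows from \eqref{nested}. Property (E1) follows from \eqref{lipdata} and Lemma \ref{lem:obstacle}.

\medskip
\noindent\textbf{Third step:} comparison of two pairs.

Let $(q,w)$ and $(\tilde q,\tilde w)$ belong to $\Mm(U_0)$, with $\tilde qw=0$. We claim that $w\le\tilde w$ and that
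\begin{equation}\label{twopairs}
\Big|\int_{U_0}(q-\tilde q)\varphi\Big|\le C\big(\|\tilde w\|_{L^2}^2-\|w\|_{L^2}^2\big)^{1/4}\|\varphi\|_{H^{1/2}}
\quad\text{for all $\varphi\in X$ supported in $S$}.
\end{equation}
Set $\eta=\tilde w-w\in X$, so that $\E(\eta,\varphi)=\int(q-\tilde q)\varphi$ for $\varphi\in X$. The function $\varphi=(w-\tilde w)^+$ satisfies $0\le\varphi\le w$, so $\tilde q\varphi=0$. By \eqref{markov}, $\E(\varphi,\varphi)\le\int(\tilde q-q)\varphi\le0$. Hence $\eta\ge0$. Applied with $(0,b)$ as the second pair, this also shows that the second component of any pair in $\Mm(U_0)$ is at most $b$.

Since $\kappa\beta=0$, the functions $\kappa^2w$ and $\kappa^2\tilde w$ belong to $X$. Using the signs of the functions, then $\tilde qw=0$, and then \eqref{pairs}, we obtain
\begin{align*}
\E(\eta,\kappa^2\eta)&=\int\kappa^2(q-\tilde q)\eta\le\int\kappa^2q\tilde w=\int\kappa^2(q\tilde w-\tilde qw)\\
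&=\int\kappa^2\eta-\E(w,\kappa^2\tilde w)+\E(\tilde w,\kappa^2w)
=\int\kappa^2\eta-\E(w,\kappa^2\eta)+\E(\kappa^2w,\eta).
\end{align*}
By the commutator estimate \eqref{comm} and $0\le w\le b$, the right-hand side is at most $C\|\eta\|_{L^2}$. Using \eqref{comm} again and $0\le\eta\le b$, we deduce that $\E(\kappa\eta,\kappa\eta)\le C\|\eta\|_{L^2}$. For $\varphi\in X$ supported in $S$ we have $\varphi=\kappa\varphi$, so
\[
\Big|\int(q-\tilde q)\varphi\Big|=|\E(\eta,\kappa\varphi)|\le|\E(\kappa\eta,\varphi)|+C\|\eta\|_{L^2}\|\varphi\|_{L^2}
\le C\|\eta\|_{L^2}^{1/2}\|\varphi\|_{H^{1/2}} .
\]
Since $0\le w\le\tilde w$, we have $\|\eta\|_{L^2}^2\le\|\tilde w\|_{L^2}^2-\|w\|_{L^2}^2$. This proves \eqref{twopairs}.

\medskip
\noindent\textbf{Fourth step:} proof of (E3).

For $J=[r_1,r_2]\subset[r,\tilde r]$, let
\[
q^J=\frac{P_x^{r_1}-P_x^{r_2}}{L(r_2-r_1)},\qquad w^J=\frac{W_x^{r_2}-W_x^{r_1}}{L(r_2-r_1)},
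\]
so that $Q_x^J=LFq^J$. By \eqref{nested} and \eqref{multiplier}, the pair $(q^J,w^J)$ belongs to $\Mm(A_x^r)$. In particular, $\|w^J\|_{L^2}^2\ge(1-z_x(r))\|b\|_{L^2}^2$. On $A_x^{\tilde r}$ we have $0\le W_x^{r_1}\le W_x^{r_2}\le W_x^{\tilde r}=0$, so $w^J=0$ there.

We can thus apply \eqref{twopairs} to $(q^J,w^J)$ and any pair $(\tilde q,\tilde w)\in\Mm(A_x^{\tilde r})$. First take the pair $(0,b)$. Then compare both $q^J$ and $q^{\tilde J}$ with a minimising sequence in the definition of $z_x(\tilde r)$. For $\varphi\in X$ supported in $S$, this gives
\[
\Big|\int q^J\varphi\Big|\le C\|\varphi\|_{H^{1/2}},\qquad
\Big|\int(q^J-q^{\tilde J})\varphi\Big|\le C\big(z_x(r)-z_x(\tilde r)\big)^{1/4}\|\varphi\|_{H^{1/2}} .
\]
Given $v\in V$, take $\varphi=F_0\,\chi\,|\jump v_\tau|$. It belongs to $X$, is supported in $S$, and satisfies $\|\varphi\|_{H^{1/2}}\le C\|v\|$. Since $q^J,q^{\tilde J}\ge0$ and $F_0\le F\le c_FF_0$, we obtain \eqref{E3a} and \eqref{E3b} on $\Sigma\cap\Gamma_i$.

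To conclude, define $\Theta_x^r$ in this way on each fracture that meets $\Sigma$, and let $z_x$ be the average of the corresponding functions. They are all non-increasing, so the decrease of each one over an interval is at most $\#I$ times that of the average. Summing the estimates over the fractures proves (E3).
\end{proof}

\section{Conclusion}

We have proved that the incremental scheme for quasi-static Coulomb friction has uniformly bounded variation, whatever the size of the friction coefficient, as soon as the threshold has lower envelopes. Its solutions then converge, along subsequences, to an evolution that satisfies the Signorini conditions and the Coulomb law. This covers planar fractures between elastically similar materials, all finite-dimensional systems, and the nonlocal law.

Several questions remain open. For the local law on a curved interface, or between dissimilar materials, the remainder in Lemma \ref{lem:reduction} is no longer bounded in $L^\infty$ by the energy norm, and our construction of the envelopes does not apply. For finite element discretisations, the constant in \eqref{BV} may depend on the mesh. Finally, we make no uniqueness claim, and we do not know whether each pause of the load can be reduced to a single jump.

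\appendix
\section{Appendix: the obstacle problem for the half-Laplacian}

The facts below are classical, and we include short proofs for convenience. The form $\E$ has the representation
\[
\E(w,\varphi)=c\int_\Pl\int_\Pl\frac{(w(y)-w(\tilde y))(\varphi(y)-\varphi(\tilde y))}{|y-\tilde y|^d}\dd y\dd\tilde y,\qquad c>0 .
\]
Since $U_0$ is bounded, $\E$ is coercive on $X$. The representation also shows that
\begin{equation}\label{markov}
\E(\varphi,\varphi)\le\E(w,\varphi)\qquad\text{if }\varphi=(w-\theta)^+\text{ for a constant }\theta\ge0 .
\end{equation}
For $\kappa\in C_c^\infty(\Pl)$, we have
\begin{equation}\label{comm}
|\E(\kappa w,\varphi)-\E(w,\kappa\varphi)|\le C_\kappa\|w\|_{L^2}\|\varphi\|_{L^2}.
\end{equation}
Indeed, in Fourier variables, the kernel of this bilinear form is a multiple of $(|\xi|-|\tilde\xi|)\widehat\kappa(\xi-\tilde\xi)$. It is bounded by the integrable convolution kernel $|\xi-\tilde\xi|\,|\widehat\kappa(\xi-\tilde\xi)|$.

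\begin{lemma}[Comparison principle]\label{lem:obstacle}
Let $e\in H^{1/2}(\Pl)$ be non-negative and let $h\in L^\infty(U_0)$. There is a unique non-negative $W=W[e,h]\in e+X$ such that
\[
\E(W,\varphi)+\int_{U_0}h\varphi\ge0\qquad\text{for all $\varphi\in X$ with }W+\varphi\ge0 .
\]
There is a unique $P=P[e,h]\in L^\infty(U_0)$ such that
\begin{equation}\label{multiplier}
\E(W,\varphi)=\int_{U_0}(P-h)\varphi\qquad\text{for all }\varphi\in X .
\end{equation}
It satisfies $0\le P\le\|h\|_{L^\infty}$ and $PW=0$. If $e\le\tilde e$ a.e.\ outside $U_0$ and $h\ge\tilde h$, then $W[e,h]\le W[\tilde e,\tilde h]$ and $P[e,h]\ge P[\tilde e,\tilde h]$.
\end{lemma}

\begin{proof}
Coercivity gives the uniqueness of $W$, and \eqref{multiplier} determines $P$. For $\varepsilon>0$, let $W_\varepsilon$ minimise
\[
w\mapsto\frac12\E(w,w)+\int_{U_0}\Big(hw+\frac{(w^-)^2}{2\varepsilon}\Big)
\]
over $e+X$, where $w^-=\max(-w,0)$. Comparison with $e$ shows that $(W_\varepsilon)$ is bounded in $H^{1/2}$. The functions $W_\varepsilon$ and $P_\varepsilon=W_\varepsilon^-/\varepsilon$ satisfy \eqref{multiplier}.

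The function $\varphi=(-W_\varepsilon-\varepsilon\|h\|_{L^\infty})^+$ belongs to $X$. By \eqref{markov}, $\E(\varphi,\varphi)\le\int(h-P_\varepsilon)\varphi\le0$. Hence $\varphi=0$, that is, $P_\varepsilon\le\|h\|_{L^\infty}$.

For ordered data, $\varphi=(W_\varepsilon-\tilde W_\varepsilon)^+$ belongs to $X$, and
\[
\E(\varphi,\varphi)\le\int_{U_0}(P_\varepsilon-\tilde P_\varepsilon-h+\tilde h)\varphi\le0 .
\]
Thus $W_\varepsilon\le\tilde W_\varepsilon$, and therefore $P_\varepsilon\ge\tilde P_\varepsilon$.

Along a sequence $\varepsilon\to0$, $W_\varepsilon$ converges to some $W$ weakly in $H^{1/2}$ and strongly in $L^2(U_0)$, and $P_\varepsilon$ converges to some $P$ weakly-$*$ in $L^\infty$. Equation \eqref{multiplier} and the inequalities above pass to the limit. From $W_\varepsilon^-=\varepsilon P_\varepsilon$ we get $W\ge0$, and from $P_\varepsilon W_\varepsilon\le0$ we get $PW=0$. Finally, if $\varphi\in X$ and $W+\varphi\ge0$, then $\E(W,\varphi)+\int h\varphi=\int P(W+\varphi)\ge0$.
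\end{proof}

\begin{thebibliography}{99}

\bibitem{An} L.-E. Andersson. Existence results for quasistatic contact problems with Coulomb friction. \emph{Appl. Math. Optim.}, 42:169--202, 2000.

\bibitem{AK} L.-E. Andersson and A. Klarbring. A review of the theory of static and quasi-static frictional contact problems in elasticity. \emph{Phil. Trans. R. Soc. Lond. A}, 359:2519--2539, 2001.

\bibitem{BI1} P. Ballard and F. Iurlano. Existence results for the time-incremental elastic contact problem with Coulomb friction in 2D. arXiv:2303.16298, 2023.

\bibitem{BI2} P. Ballard and F. Iurlano. Transition from continuous to jumping solutions in 2D quasi-static elastic contact problems with Coulomb friction: the mathematics underlying the onset of brake squeal. arXiv:2508.04863, 2025.

\bibitem{CPR} M. Cocu, E. Pratt and M. Raous. Formulation and approximation of quasistatic frictional contact. \emph{Internat. J. Engrg. Sci.}, 34:783--798, 1996.

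\bibitem{DHM} J. Droniou, J. Hennicker and R. Masson. Numerical analysis of a two-phase flow discrete fracture model. arXiv:1612.07373, 2016.

\bibitem{Du} G. Duvaut. \'Equilibre d'un solide \'elastique avec contact unilat\'eral et frottement de Coulomb. \emph{C. R. Acad. Sci. Paris S\'er. A}, 290:263--265, 1980.

\bibitem{DL} G. Duvaut and J.-L. Lions. \emph{Les in\'equations en m\'ecanique et en physique}. Dunod, Paris, 1972.

\bibitem{EJK} C. Eck, J. Jaru\v sek and M. Krbec. \emph{Unilateral Contact Problems: Variational Methods and Existence Theorems}. Chapman \& Hall/CRC, 2005.

\bibitem{EM} M. Efendiev and A. Mielke. On the rate-independent limit of systems with dry friction and small viscosity. \emph{J. Convex Anal.}, 13:151--167, 2006.

\bibitem{Kl} A. Klarbring. Examples of non-uniqueness and non-existence of solutions to quasistatic contact problems with friction. \emph{Ingenieur-Archiv}, 60:529--541, 1990.

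\bibitem{KM} M. Kunze and M. D. P. Monteiro Marques. On parabolic quasi-variational inequalities and state-dependent sweeping processes. \emph{Topol. Methods Nonlinear Anal.}, 12:179--191, 1998.

\bibitem{MMG} J. A. C. Martins, M. D. P. Monteiro Marques and F. Gastaldi. On an example of non-existence of solution to a quasistatic frictional contact problem. \emph{Eur. J. Mech. A Solids}, 13:113--133, 1994.

\bibitem{MSGM} J. A. C. Martins, F. M. F. Sim\~oes, F. Gastaldi and M. D. P. Monteiro Marques. Dissipative graph solutions for a 2 degree-of-freedom quasistatic frictional contact problem. \emph{Internat. J. Engrg. Sci.}, 33:1959--1986, 1995.

\bibitem{MR} A. Mielke and R. Rossi. Existence and uniqueness results for a class of rate-independent hysteresis problems. \emph{Math. Models Methods Appl. Sci.}, 17:81--123, 2007.

\bibitem{MRS} A. Mielke, R. Rossi and G. Savar\'e. Modeling solutions with jumps for rate-independent systems on metric spaces. \emph{Discrete Contin. Dyn. Syst.}, 25:585--615, 2009.

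\bibitem{Mo} J. J. Moreau. Evolution problem associated with a moving convex set in a Hilbert space. \emph{J. Differential Equations}, 26:347--374, 1977.

\bibitem{NJH} J. Ne\v cas, J. Jaru\v sek and J. Haslinger. On the solution of the variational inequality to the Signorini problem with small friction. \emph{Boll. Un. Mat. Ital. B (5)}, 17:796--811, 1980.

\bibitem{RC} R. Rocca and M. Cocu. Existence and approximation of a solution to quasistatic Signorini problem with local friction. \emph{Internat. J. Engrg. Sci.}, 39:1233--1255, 2001.

\end{thebibliography}

\end{document}
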